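\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\C{\mathbf C}\def\F{\mathbf F}
\def\A{\mathbf A}\def\O{\mathcal O}\def\TT{\mathbb T}
\def\VV{\mathbb V}\def\cV{\mathcal V}\def\Lp{\mathscr L_p}
\def\bg{\mathbf g}\def\bh{\mathbf h}\def\bG{\mathbf G}
\def\su{\mathsf u}\def\sv{\mathsf v}\def\nr{\mathrm n}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\unr}{unr}\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\End}{End}

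\begin{document}

\title[Diagonal cycles]{Non-vanishing of diagonal cycles and Selmer groups of triple products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f,g,h$ be newforms of the same squarefree level and of balanced weights, and let $p$ be a good prime at which $f$ is ordinary. We prove a rank one converse theorem for their triple product: if the Bloch--Kato Selmer group has dimension one and satisfies the analogue of Skinner's localization condition at $p$, then it is spanned by the Abel--Jacobi image of the generalized Gross--Kudla--Schoen cycle. We assume that the finite local root numbers are $+1$ and impose an inequality on the weights, but we assume nothing about the residual representations. The main step shows that a zero of the triple product $p$-adic $L$-function at such a point, which is outside its range of interpolation, produces a Selmer class. The class comes from congruences between cusp forms on $\SO(6,2)$ and a product of two quaternionic theta series.
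\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Skinner \cite{Sk} and W.~Zhang \cite{Zh} showed that a Selmer group of rank one can force a Heegner point to have infinite order. H.~Wang \cite{W1} extended Zhang's argument to Heegner cycles of higher weight. These theorems confirm cases of the prediction of Beilinson, Bloch and Kato that Selmer classes come from algebraic cycles. The theory for $\GL_2$ has since advanced a great deal; see for instance \cite{LPV,LZ}, and \cite{OA,BT} for elliptic curves at every prime. Each converse theorem needs a \emph{lower} bound for a Selmer group. In the works just named this comes from congruences on a unitary group, as in \cite{SU,Wan}.

After Heegner cycles, the basic examples are the diagonal cycles of Gross, Kudla and Schoen \cite{GK,GS}, whose classes lie in the Selmer group of a triple product. Euler system arguments with these cycles give upper bounds for that group \cite{Liu,W2}. As far as we know, there has been no converse theorem for a triple of forms without complex multiplication. What is missing is a lower bound at a point where the $p$-adic $L$-function does not interpolate a complex value. Theorems that produce Selmer classes from a zero of the complex $L$-function do not help, because here that zero is forced by the sign. In this article we prove such a lower bound and deduce the analogue of Skinner's theorem for diagonal cycles.

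\subsection{Main results}
Let $N\geq5$ be squarefree. Let $f,g,h$ be normalized newforms for $\Gamma_0(N)$ of even weights $k,k_g,k_h\geq2$, and let $p\geq5$ be a prime not dividing $N$. For $\ell\mid N$ write $a_\ell(f)=\varepsilon_\ell(f)\ell^{k/2-1}$, so that $\varepsilon_\ell(f)=\pm1$, and similarly for $g$ and $h$. We assume throughout:
\begin{gather}
\varepsilon_\ell(f)\varepsilon_\ell(g)\varepsilon_\ell(h)=-1\quad\text{for every }\ell\mid N;\tag{Sign}\\
a_p(f)\text{ is a $p$-adic unit};\tag{Ord}\\
k\geq|k_g-k_h|+4.\tag{Wt}
\end{gather}
Condition (Sign) says that all finite local root numbers of the triple product are $+1$. If $k$ is the largest weight, then (Wt) excludes only the triples of the shape $(k,k,2)$.

Let $\chi$ be the cyclotomic character. Let $\rho_f,\rho_g,\rho_h$ be the $p$-adic Galois representations of the three forms, twisted so as to have determinant $\chi$. Put
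\[
\sigma=\rho_g\otimes\rho_h(-1),\qquad V=\rho_f\otimes\sigma .
\]
Let $\alpha$ be the unit root of the Hecke polynomial of $f$ at $p$. The restriction of $\rho_f$ to $G_{\Q_p}$ has a stable line $\rho_f^+$ with quotient $\rho_f^-=\chi^{1-k/2}\unr(\alpha)$. Put $V^\pm=\rho_f^\pm\otimes\sigma$.

The weights are \emph{balanced} if each is smaller than the sum of the other two. In that case the generalized Gross--Kudla--Schoen cycle on a product of three Kuga--Sato varieties has an Abel--Jacobi image $\kappa(f,g,h)\in H^1_{\rm f}(\Q,V)$; see \cite{DR,BSV}.

\begin{thm}\label{A}
Suppose that the weights are balanced, that $\dim H^1_{\rm f}(\Q,V)=1$, and that
\begin{equation}\tag{Loc}
\text{the map }H^1_{\rm f}(\Q,V)\to H^1(\Q_p,V^-)\text{ is non-zero.}
\end{equation}
Then $\kappa(f,g,h)\neq0$. Hence the diagonal cycle has infinite order in the Chow group, and its class spans $H^1_{\rm f}(\Q,V)$.
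\end{thm}

The forms $g$ and $h$ need not be ordinary, and the three forms need not be distinct.

\begin{cor}\label{B}
Let $f$ be ordinary at $p$, of weight $k\geq4$, with $\varepsilon_\ell(f)=-1$ for all $\ell\mid N$ and $L(f,k/2)\neq0$. Suppose that $H^1_{\rm f}(\Q,\Sym^3\rho_f(-1))$ is spanned by one class whose restriction to $G_{\Q_p}$ does not come from the line $(\rho_f^+)^{3}(-1)$. Then this group is spanned by $\kappa(f,f,f)$.
\end{cor}

Theorem \ref{A} follows from a statement about a $p$-adic $L$-value. Let $t=(k-k_g-k_h)/2$, let $d$ be Serre's derivation, and let $g^{[p]}$ be $g$ with the coefficients of index divisible by $p$ removed. Let $e$ be the ordinary projector and $f_\alpha$ the ordinary $p$-stabilization of $f$. Define
\begin{gather*}
\Lp(f,g,h)=\text{the coefficient of $f_\alpha$ in }e(d^tg^{[p]}\cdot h),\\
\Sel^+(V)=\ker\big(H^1(\Q,V)\to H^1(\Q_p,V^-)\big).
\end{gather*}
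The first is a value of the $f$-unbalanced triple product $p$-adic $L$-function. For balanced weights we have $t<0$, and the point lies outside the range of interpolation.

\begin{thm}\label{C}
If $\Lp(f,g,h)=0$, then $\Sel^+(V)\neq0$.
\end{thm}

Here is an outline of the proof. We use an adjoint orthogonal group $G$ of signature $(2,6)$ which, by triality, is a quaternionic unitary group in two ways. We lift $g$ to $G$ by one of the resulting theta correspondences and $h$ by the other, and form a twisted product $\Psi$ of the two lifts. Two families of Fourier coefficients of $\Psi$ are elliptic modular forms.
\begin{itemize}
\item The singular coefficients are those of $d^tg^{[p]}\cdot h$. Their $f$-component is $\Lp(f,g,h)$.
\item The coefficients at scalar matrices are those of the product of a cusp form and an Eisenstein series. Their $f$-component is a Rankin--Selberg $L$-value on the edge of the critical strip, which is not zero.
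\end{itemize}
The Hecke operators of $G$ act on both families by the same formula. So if $\Lp(f,g,h)=0$ we obtain a $p$-adic cuspidal eigensystem with Galois representation
\[
\psi=\rho_f\oplus\sigma\oplus\rho_f^\vee .
\]
Ribet's method \cite{Ri} then gives a class in $\Sel^+(V)$ or a Kummer class, and we rule out the second possibility.

We have not been able to remove (Loc), which is the analogue of the localization hypothesis in \cite{Sk}. Nor do we treat the weights $(2,2,2)$: there the Rankin--Selberg value above becomes a non-critical $p$-adic value, whose non-vanishing we cannot prove. We obtain no information about heights or about the complex derivative.

Several ideas are borrowed. The passage from Theorem \ref{C} to Theorem \ref{A} follows \cite{Sk}. A theta lift whose constant term is a period, together with a non-vanishing statement in characteristic zero, is used on $\mathrm U(3,1)$ in \cite{OA}; see \cite{BT}. The approximation argument of \S\ref{approx} is Hida's \cite{Hi2}, and the treatment of Kummer classes follows the pattern of \cite{BC1}. The form $\Psi$ was suggested by Kim's singular form on $E_7$ \cite{Kim} and by the dual pair $\mathrm{SL}_2^3\times\mathrm{Spin}_8$ studied in \cite{We,YW}, although no exceptional group appears in our proofs. The parameter $\psi$ also occurs in Jiang's work on the complex central value \cite{Ji}, and numerical evidence for related congruences on $\SO(4,4)$ is given in \cite{BDM}. A different non-vanishing criterion for diagonal classes, using bad reduction, is in \cite{SS}.

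\subsection{Notations and conventions}
We fix an isomorphism $\C\cong\C_p$. The coefficient field $E/\Q_p$ is finite and sufficiently large, with ring of integers $\O$. Frobenius elements are arithmetic, $\unr(x)$ sends Frobenius to $x$, and $\chi$ has Hodge--Tate weight $1$. We write $\su_\ell,\sv_\ell$ for the usual operators $U_\ell,V_\ell$ on elliptic modular forms.

If $N$ has an odd number of prime factors, we put $D=N$ and choose a prime $q\nmid Np$. Otherwise we choose a prime $q\mid N$ and put $D=N/q$. Let $S$ be the set of primes dividing $Dpq$, and $G_S$ the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. A prime is \emph{good} if it is not in $S$. Let $B$ be the definite quaternion algebra of discriminant $D$, with reduced norm $\nr$ and a maximal order $R$. We write $B_f=B\otimes\A_f$, and normalize Haar measure so that $\widehat R^\times$ has volume $1$.

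\section{\texorpdfstring{$p$}{p}-adic modular forms on an orthogonal group}

\subsection{The group}
Let $J$ be the space of Hermitian $2\times2$ matrices over $B$. The determinant is a quadratic form of signature $(1,5)$ on $J$. Let $\VV$ be the sum of $J$ and a hyperbolic plane, and put $G=\mathrm{PGSO}(\VV)$. This group is split at the primes not dividing $D$.

Let $MU$ be the stabilizer of an isotropic line in the hyperbolic plane. The characters of $U$ are indexed by $T\in J$. The Levi subgroup $M=\mathrm{GSO}(J)$ acts on indices on the right, with $\det(Tm)=\delta(m)\det T$. We write $[u]\in M$ for multiplication by the scalar $u$, and $M(\Q)^+$ for the stabilizer of the positive cone.

Let $\widetilde G$ be the identity component of the similitude group of the split skew-Hermitian space $B^4$. Triality identifies $G$ with $\widetilde G/\mathbf G_m$ and $MU$ with the Siegel parabolic; see \cite{Kr} for the classical picture. The element $m(A,\nu)=\mathrm{diag}(A,\nu A^{*-1})$ acts by
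\[
T\,m(A,\nu)=\nu^{-1}A^*TA,\qquad \delta(m(A,\nu))=\Nrd(A)/\nu^2 .
\]
The map $T\mapsto T^\sharp=\tr(T)-T$ is an isometry of $J$ of determinant $-1$ which preserves the positive cone. Conjugation by it is an outer involution $\dagger$ of $G$. It preserves $MU$ and acts holomorphically on the tube domain, and
\[
m(A,\nu)^\dagger=m(A^{*-1},\nu/\Nrd A).
\]

We consider levels $K=\prod K_\ell$ with $K_\ell$ hyperspecial for $\ell\nmid Dq$. For $\ell\mid D$ we require that $K_\ell$ contain $[\Z_\ell^\times]$ and have an Iwahori factorization with respect to $MU$, and that the character of index $1\in J$ be trivial on $U(\Q_\ell)\cap K_\ell$.

\subsection{Fourier expansions and Hecke operators}
Let $W$ be an irreducible algebraic representation of $M$ of highest weight $(\lambda_0;\lambda_1,\lambda_2,\lambda_3)$, where $[u]$ acts by $u^{\lambda_0}$. A holomorphic form of weight $W$ has Fourier coefficients $a(T,m)\in W^\vee$, for $T\geq0$ and $m\in G(\A_f)$. They satisfy $a(T\gamma^{-1},\gamma m)=\gamma\, a(T,m)$ for $\gamma\in M(\Q)^+$. The infinitesimal character is given by the eight integers
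\begin{equation}\label{inf}
\pm(\lambda_0-3),\quad\pm(\lambda_1+2),\quad\pm(\lambda_2+1),\quad\pm\lambda_3 .
\end{equation}
We call $W$ \emph{regular} if $\lambda_0-3$ is the largest of these and any two of them differ by at least $2$.

For a form of level $K$ and a vector $w\in W$, define the \emph{avatar}
\[
F(T,m)=a(T,m)(m_pw),\qquad m\in M(\Q_p)\times G(\A_f^p).
\]
It is a bounded $\C_p$-valued function, and $F(T\gamma^{-1},\gamma m)=F(T,m)$. Let $\cV$ be the uniform closure of the span of all avatars of level $K$. Let $\cV^0$ be the closure of the span of the avatars of cusp forms of regular weight.

Consider the operator $\ell^{-3}[K_\ell[\ell]K_\ell]$. We call it $T_\ell$ if $\ell\nmid Dq$ and $U_\ell$ if $\ell\mid D$. The eigenvalue of $T_\ell$ is the trace of the Satake parameter in the standard representation of $\SO_8$. The Iwasawa decomposition of this minuscule double coset gives, for $m_\ell\in M(\Q_\ell)$ with $Tm_\ell$ integral,
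\begin{equation}\label{hecke}
(T_\ell a)(T,m)=\ell^3a(T,m[\ell]_\ell)+\ell^{-2}\sum_\gamma a(T,m\gamma)+\ell^{-3}a(T,m[\ell]_\ell^{-1}).
\end{equation}
Here $\gamma=m(A,\ell)$ with $A\in\GL_4(\Q_\ell)$, and $A\Z_\ell^4$ runs over the preimages in $\Z_\ell^4$ of the planes in $\F_\ell^4$. For $U_\ell$ only the first term is present. At $p$ we define
\[
(\langle u\rangle F)(T,m)=F(T,m[u]_p)\quad(u\in\Z_p^\times),\qquad
(U_pF)(T,m)=1_{J(\Z_p)}(Tm_p)\,F(T,m[p]_p).
\]
The operators $\langle u\rangle$, $U_\ell$ ($\ell\mid Dp$) and $T_\ell$ ($\ell$ good) commute and have norm at most one.

\subsection{Approximation by cusp forms}\label{approx}
The Shimura variety of $\widetilde G$ is a union of components of a PEL moduli space of type D, with good reduction at $p$. Choose a neat level normalized by $K$, so that forms on $G$ of level $K$ are the invariants of a finite group. Let $X/\Z_p$ be a smooth projective toroidal compactification, with boundary $\partial$, and let $\pi:X\to X^{\min}$ be the map to the minimal compactification \cite{La1}. We use the following facts.
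\begin{enumerate}
\item[(a)] We have $R^i\pi_*\mathcal W(-\partial)=0$ for $i>0$, for the canonical extension $\mathcal W$ of any automorphic bundle over $\Z_p$ or $\F_p$ \cite[Theorem 3.9]{La2}.
\item[(b)] The ordinary locus of $X^{\min}_{\F_p}$ is affine. It is the non-vanishing locus of a form $\mathrm{Ha}$ lifting a power of the Hasse invariant. After taking a norm, $\mathrm{Ha}$ has level $K$, its weight is a power of $\delta$, and all its expansions are $1$ modulo $p$.
\item[(c)] Over the ordinary locus $X^{\rm ord}$ there is the Igusa tower, a pro-\'etale torsor under $\GL_4(\Z_p)\times\Z_p^\times$ which trivializes the automorphic bundles. A form and a vector $w$ define a function on the tower, whose expansions at the zero-dimensional cusps are the avatar.
\end{enumerate}
The one-dimensional boundary components of $X^{\min}$ are modular curves. Hence every component of the Igusa tower modulo $p$, and every component of its boundary, meets the fibre over a zero-dimensional cusp. The $q$-expansion principle therefore shows that an element $F\in\cV$ of norm at most one is a function on the tower. It vanishes on the boundary if $F(T,m)=0$ whenever $\det T=0$.

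\begin{lemma}
The operator $U_p$ preserves $\cV$, and $e=\lim U_p^{n!}$ exists pointwise on $\cV$.
\end{lemma}

\begin{proof}
Let $F$ be an avatar. Multiply the underlying form by $\mathrm{Ha}^{p^j}$ and apply $p^{\lambda_0-3}T_p$, where $\lambda_0$ is the new central weight. In terms of avatars, the first term of \eqref{hecke} is $U_p$. The other terms are bounded multiples of $p^{\lambda_0}$. So the result tends to $U_pF$ as $j\to\infty$.

The functions $U_p^nF$ come from forms of a fixed weight and a fixed parahoric level at $p$. They span a finite-dimensional space, on which $e$ exists. Both assertions pass to the closure.
\end{proof}

\begin{proposition}\label{cusp}
If $F\in\cV$ satisfies $F(T,m)=0$ whenever $\det T=0$, then $F\in\cV^0$.
\end{proposition}

\begin{proof}
A finite smooth $\Z_p[M(\Z_p)]$-module $\tau$ defines, through the Igusa tower, a coherent sheaf $\mathcal E_\tau$ on $X^{\rm ord}$. We claim that
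\begin{equation}\label{acyclic}
H^i(X^{\rm ord},\mathcal E_\tau(-\partial))=0\qquad(i>0).
\end{equation}
It suffices to treat irreducible $\tau$. Such a module is the restriction of an algebraic representation of $\GL_4\times\mathbf G_m$ over $\F_p$, so the claim follows from (a) and (b).

Consider the algebraic representations $W$ for which the last six numbers in \eqref{inf} differ pairwise by at least $2$. We show that $\Z_p[[M(\Z_p)]]\to\prod_W\End(W)$ is injective. Let $\phi_0$ be the highest weight matrix coefficient of one such $W$, with $\phi_0(1)=1$. For any regular function $\phi$ on $M$ and all large $j$, the function $\phi\phi_0^j$ is a sum of matrix coefficients of such representations. Take $j=(p-1)p^i$ and let $i\to\infty$. We find that a measure in the kernel vanishes on the open set where $\phi_0$ is a unit. The same holds for the translates of this set, so the measure is zero.

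By compactness, each $\tau=(\Z/p^n)[M(\Z/p^r)]$ is therefore a quotient of a lattice in a finite sum of these representations. Now assume that $F$ has norm at most one. Modulo $p^n$ it is a linear combination of coordinates of sections of $\mathcal E_\tau(-\partial)$, for some $r$. By \eqref{acyclic} these sections lift to cuspidal sections, on the formal ordinary locus, of the bundle attached to the lattice. By (a) and (b), the lifts are limits of quotients of classical cusp forms by $\mathrm{Ha}^{p^j}$, with $j$ as large as we like. The numerators then have regular weight, and the expansions of the denominators tend to $1$. Finally we average over a finite group to return to level $K$. This loses only a fixed power of $p$.
\end{proof}

\subsection{Galois representations}
Let $\mathcal H$ be the polynomial algebra over $\O$ on the $U_\ell$ for $\ell\mid Dp$, the $\langle u\rangle$, and the coefficients of the standard Hecke polynomials at good primes. A \emph{classical point} is a system of $\mathcal H$-eigenvalues occurring in the span of the $eF$, where $F$ runs over avatars of cusp forms of regular weight and level $K$.

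\begin{proposition}\label{galois}
Let $z$ be a classical point of central weight $\lambda_0$. There is a continuous semisimple representation $\rho_z:G_S\to\mathrm O_8(\overline\Q_p)$ with the following properties.
\begin{enumerate}
\item For good $\ell$, the characteristic polynomial of $\rho_z(\Frob_\ell)$ is the Hecke polynomial of $z$. Its roots have complex absolute value $1$.
\item At $p$ it is crystalline with distinct Hodge--Tate weights, and it has a $G_{\Q_p}$-stable line with character $\chi^{\lambda_0-3}\unr(z(U_p))^{-1}$.
\item Let $\ell\mid D$ and $\nu=z(U_\ell)\neq0$. Then $\nu$ is an eigenvalue of every Frobenius lift at $\ell$. If $\nu=\pm1$, then the Frobenius-semisimplified Weil--Deligne representation has a direct summand $\unr(\nu)^{\oplus2}$ on which the monodromy is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Restricting from $G$ to $\SO(\VV)$, we find a cuspidal representation $\Pi$ giving rise to $z$. We use Arthur's classification \cite{Ar}, completed in \cite{AGIKMS,HD}, in the form proved for all even orthogonal groups by Chen and Zou. By \cite[Theorem 2.1]{CZ1}, $\Pi$ has an Arthur parameter. It is obtained there by a theta lift in the stable range, so its infinitesimal character is \eqref{inf}; compare \cite{Shin}.

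No two of the numbers \eqref{inf} differ by $1$, and none is zero. So the parameter is generic, and it is a sum of self-dual cuspidal representations of groups $\GL_n$ with $n$ even. Each summand is regular algebraic after a twist by $|\det|^{1/2}$. By the multiplicity formula for generic parameters \cite[\S2.3]{CZ1}, every $\Pi_\ell$ lies in the $L$-packet of the local parameter.

The summands are tempered. They have Galois representations which satisfy local-global compatibility and are crystalline at $p$, with Hodge--Tate weights \eqref{inf}; see \cite[Theorem 2.1.1]{BLGGT} and \cite{Ca}. Since the multiplier is trivial, these representations are orthogonal by the sign theorem \cite{BC2}. Let $\rho_z$ be their sum. This gives (1).

The number $p^{3-\lambda_0}z(U_p)$ is a Satake eigenvalue at $p$, hence an eigenvalue of crystalline Frobenius. As $z(U_p)$ is a unit, its valuation is the smallest jump of the Hodge filtration. An eigenline is therefore weakly admissible, which gives (2).

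In (3), the theory of Jacquet modules gives an embedding $\Pi_\ell\hookrightarrow\unr(\nu)\rtimes\Pi_0$, with $\Pi_0$ an irreducible representation of $\SO(J)(\Q_\ell)$. The local correspondence preserves standard $\gamma$-factors \cite{CZ2}. These are multiplicative and determine the unramified constituents of the semisimplified parameter, so $\unr(\nu)$ is such a constituent. If $\nu=\pm1$, then $\Pi_0$ is tempered by Casselman's criterion, because $\Pi_\ell$ is tempered and $\unr(\nu)$ is unitary. Compatibility with tempered induction \cite{CZ2} shows that the parameter of $\Pi_\ell$ is the sum of $\unr(\nu)^{\oplus2}$ and the parameter of $\Pi_0$.
\end{proof}

Let $\TT$ be the inverse limit of the images of $\mathcal H$ on the finite-dimensional stable subspaces of the span of the $eF$. It is a compact ring. It acts on $e\cV^0$, and $x\mapsto xF$ is continuous for each $F\in e\cV^0$.

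\begin{lemma}\label{T}
There is a continuous $8$-dimensional determinant of $G_S$ over $\TT$ interpolating the $\rho_z$. Each local factor of $\TT$ is Noetherian, and its classical points are Zariski dense.
\end{lemma}

\begin{proof}
The good Hecke operators act semisimply, so the closed subalgebra they generate embeds in $\prod_z\overline\Z_p$. By Chebotarev's theorem it contains the coefficients of the characteristic polynomials of all elements of $G_S$. This gives the determinant. A local factor of $\TT$ is then a quotient of a power series ring in finitely many variables over a deformation ring of determinants, which is Noetherian \cite{Ch}.

An element of $\TT$ vanishing at all classical points acts nilpotently on the contribution of each automorphic representation. The order of nilpotence is bounded uniformly, by Bernstein's uniform admissibility theorem at the primes dividing $Dp$. So the element is nilpotent.
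\end{proof}

\section{A product of two theta series}

\subsection{The construction}
Write points of $B^2\times\Q^\times$ as $\xi=(x,u)$, with $x=(x_1,x_2)$ a row vector. Put
\[
b\xi=(bx,u/\nr(b)),\qquad \xi\, m(A,\nu)=(xA,u/\nu),\qquad T(\xi)=ux^*x,\qquad z(\xi)=u\,\nr(x_1).
\]
The Weil representation of the quaternionic dual pair \cite{Ku}, extended to similitudes, is a representation $\omega$ of $\widetilde G(\A)\times B_\A^\times$ on functions of $\xi$. The group $B_\A^\times$ acts by translation, $U$ acts by the character of index $T(\xi)$, and $m\in M$ sends $\phi(\xi)$ to $|\delta(m)|\phi(\xi m)$. The theta lift of a form with trivial central character is a form on $G$.

We use $\omega\otimes\omega^\dagger$, acting on functions of pairs. For this representation the index and the action of $M$ are
\[
T(\xi,\xi')=T(\xi)+T(\xi')^\sharp,\qquad(\xi,\xi')m=(\xi m,\xi'm^\dagger).
\]
Sums over rational points are always restricted to $u,u'>0$.

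For even $j$ let $L_j=\Sym^{j-2}\otimes\det^{1-j/2}$, viewed as a representation of $B^\times$. Let $\bg:B_f^\times\to L_{k_g}$ and $\bh:B_f^\times\to L_{k_h}$ be vectors in the Jacquet--Langlands transfers of $g$ and $h$, fixed by $R_\ell^\times$ for $\ell\neq q$. Thus $\bg(\gamma b)=\gamma\,\bg(b)$ for $\gamma\in B^\times$. Put $k'=|k_g-k_h|+2$. Fix an equivariant surjection $\pr:L_{k_g}\otimes L_{k_h}\to L_{k'}$ and a non-zero linear form $v$ on $L_{k'}$. Then
\[
P(\xi,\xi')=z(\xi)^{k_g/2-1}z(\xi')^{k_h/2-1}\cdot v\circ\pr\circ(x_1^{-1}\otimes x_1'^{-1})
\]
is a $B^\times\times B^\times$-equivariant polynomial with values in $(L_{k_g}\otimes L_{k_h})^\vee$.

Define a Schwartz function $\Phi=\bigotimes\Phi_\ell$ as follows.
\begin{itemize}
\item For good $\ell$, it is the characteristic function of the pairs with $x,x'\in R_\ell^2$ and $u,u'\in\Z_\ell^\times$.
\item For $\ell\mid Dp$, we impose in addition that $z(\xi)\in\Z_\ell^\times$.
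\item The function $\Phi_q$ is invariant under $[\Z_q^\times]$, and is chosen in Proposition \ref{scalar}.
\end{itemize}
Choose $K$ so that $K^p$ fixes $\Phi$. For $m\in M(\Z_p)\times G(\A_f^p)$, put
\begin{equation}\label{Psi}
\Psi(T,m)=\delta(m_p)^2\iint\sum_{T(\xi,\xi')=T}(m\Phi)(b^{-1}\xi,b'^{-1}\xi')\,
\big\langle(z^tP)((\xi,\xi')m_p),\,\bg(b)\otimes\bh(b')\big\rangle\,db\,db'.
\end{equation}
The integral is over $(B^\times\backslash B_f^\times)^2$. In $z^t$ the function $z$ is evaluated on the first variable, where it is a $p$-adic unit. We extend $\Psi$ to all $m_p\in M(\Q_p)$ by invariance under $M(\Q)^+$.

\begin{lemma}\label{inV}
The limit $e\Psi=\lim U_p^{n!}\Psi$ exists and lies in $\cV$. Moreover $\langle u\rangle\Psi=u^{k/2+2}\Psi$.
\end{lemma}

\begin{proof}
For an equivariant polynomial $Q$, define $\Psi_Q$ by \eqref{Psi}, with $Q$ in place of $z^tP$ and without the condition $z(\xi)\in\Z_p^\times$. This function is bounded, because $b_p^{-1}\bg(b)$ and $b_p^{-1}\bh(b)$ are.

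Let $T_1,\dots,T_6$ be the coordinates of $T(\xi,\xi')$. At $u=u'=1$ they are quadratic forms in $(x,x')$. Call $Q$ harmonic if it is killed by the six corresponding Laplacians. The harmonic polynomials form an $M$-stable space. For harmonic $Q$, the archimedean vector $Q\exp(-2\pi\tr T(\xi,\xi'))$ is holomorphic, by the usual computation of the Fourier transform of a polynomial times a Gaussian \cite{KV}. So $\Psi_Q$ is then a sum of avatars of holomorphic theta lifts.

In general, the Fischer decomposition gives $Q=Q_0+\sum T_iQ_i$, with $Q_0$ harmonic and all $Q_i$ equivariant. Since $\Psi_{T_iQ_i}(T,m)=(Tm_p)_i\Psi_{Q_i}(T,m)$, we have $U_p^n\Psi_{T_iQ_i}\to0$. Hence $e\Psi_Q=e\Psi_{Q_0}\in\cV$.

Finally, $\Psi$ is the uniform limit of the $\Psi_Q$ with $Q=z^{t+(p-1)p^j}P$. The last assertion holds because $\delta^2z^tP$ is homogeneous of degree $k/2+2$ under $[u]$.
\end{proof}

For good $\ell$ define
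\begin{equation}\label{bT}
\mathbf T_\ell=\frac{\ell^{k/2}}{\ell+1}\big(T_\ell-\tr\sigma(\Frob_\ell)\big).
\end{equation}
The eigenvalue $\mathbf T_\ell=a_\ell(f)$ corresponds to the eigenvalue $T_\ell=\tr\psi(\Frob_\ell)$.

\subsection{The singular coefficients}

\begin{proposition}\label{singular}
The restriction of $e\Psi$ to $\{\det T=0\}$ is a finite sum of simultaneous eigenfunctions of the $\mathbf T_\ell$. Their systems of eigenvalues are those of ordinary elliptic eigenforms of weight $k$. If $\Lp(f,g,h)=0$, then the system of $f$ does not occur.
\end{proposition}

\begin{proof}
We have $\Psi(0,m)=0$. By invariance under $M(\Q)^+$, it suffices to consider $T=\mathrm{diag}(n,0)$ and $m_p\in M(\Z_p)$. These coefficients form the constant term along the stabilizer of an isotropic plane in $\VV$. The Levi subgroup of this parabolic in $\SO(\VV)$ is $\GL_2\times\SO(B)$.

The pairs that contribute have $x=(x_1,0)$ and $x'=(0,x_2')$. On functions of these variables, $\GL_2$ acts through two copies of the Weil representation attached to $(B,\nr)$. Write $m\Phi$ as a sum of products. The two integrals in \eqref{Psi} are then Shimizu lifts \cite{Shz}. They are holomorphic forms $g'$ and $h'$, of level prime to $p$, in the representations generated by $g$ and $h$.

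If $n_1=u\,\nr(x_1)$ is the index in the first lift, then $z(\xi m_p)=cn_1$, with $c\in\Z_p$ depending only on $m_p$. Thus the constant term is a finite linear combination of forms $d^tg'^{[p]}\cdot h'$, and $U_p$ acts on it as $\su_p$. By Hida's theory \cite{Hi1} its ordinary part is classical of weight $k$. The tame level is bounded independently of $m$, so only finitely many eigensystems occur.

The group $\SO(B)$ acts on the constant term through $\bg\boxtimes\bh$, which has parameter $\sigma$. The central element $m(\mathrm{diag}(1,a),1)$ of $\GL_2$ fixes the contributing pairs up to the centre of $B^\times\times B^\times$. It therefore acts by $|\delta|^2=|a|^4$, while the square root of the modulus character is $|a|^5$. So in normalized induction the $\GL_2$-component is twisted by $|\det|^{-1/2}$. On the part belonging to an eigenform $f_1$, the Satake transform now gives
\[
T_\ell=(\ell^{1/2}+\ell^{-1/2})\,\ell^{(1-k)/2}a_\ell(f_1)+\tr\sigma(\Frob_\ell).
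\]
That is, $\mathbf T_\ell=a_\ell(f_1)$.

The map sending $(g',h')$ to the $f$-isotypic part of $e(d^tg'^{[p]}\cdot h')$ is $\GL_2(\A_f^p)$-equivariant, so it defines an invariant trilinear form. Local trilinear forms are unique up to scalars, and are non-zero on three spherical vectors \cite{Pr}. At $\ell\mid N$, condition (Sign) implies that they are non-zero on the three new vectors \cite[Proposition 6.3]{GP}. So the map is zero as soon as it vanishes on $(g,h)$, that is, as soon as $\Lp(f,g,h)=0$.
\end{proof}

\subsection{The coefficients at scalar matrices}
For $\ell\neq q$ put $\phi_\ell(\xi)=\Phi_\ell(\xi,\xi)$. Let $\phi_q$ be any Schwartz function invariant under $[\Z_q^\times]$, and put $\phi=\bigotimes\phi_\ell$. With $\bG=\pr(\bg\otimes\bh)$, define
\begin{equation}\label{Theta}
\Theta=\sum_nc(n)e^{2\pi in\tau},\qquad
c(n)=\int_{B^\times\backslash B_f^\times}\sum_{\tr T(\xi)=n}\phi(b^{-1}\xi)\,z(\xi)^{k/2-2}\,v(x_1^{-1}\bG(b))\,db .
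\end{equation}

\begin{proposition}\label{scalar}
Given $\phi_q$, one can choose $\Phi_q$ so that
\[
\Big(\prod_{\ell\mid r}\mathbf T_\ell\,\Psi\Big)(n\cdot1,1)=c(nr)
\]
for all positive integers $n$ whose prime factors divide $Dp$, and all products $r$ of distinct odd good primes.
\end{proposition}

\begin{proof}
The equation $T(\xi,\xi')=n\cdot1$ says that $T(\xi)-T(\xi')$ is the scalar $n-\tr T(\xi')$. Both matrices have rank at most one, and $n\neq0$. Comparing traces and determinants, we see that the equation holds exactly when $\tr T(\xi)=n$ and $T(\xi')=T(\xi)$. Equivalently, $\tr T(\xi)=n$ and $\xi'=\gamma\xi$ for a unique $\gamma\in B^\times$. The same is true over $\Q_\ell$.

We unfold the sum over $\gamma$ against the integral over $b'$. It remains to understand the function $\Phi(b^{-1}\xi,b'^{-1}\xi)$ on $B_f^\times\times B_f^\times$, one prime at a time.

For $\ell\neq q$, it equals $\phi_\ell(b^{-1}\xi)\,1_{R_\ell^\times}(b^{-1}b')$. Indeed $b^{-1}x$ is a primitive vector: its first entry is a unit if $\ell\mid Dp$, and its norm is a unit if $\ell$ is good. Hence $b'^{-1}b$ is integral, and its norm is a unit.

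At $q$, the pairs $(\xi,b\xi)$ with $\tr T(\xi)\in\Z_q^\times$ form a closed set. On this set we prescribe
\[
\Phi_q(\xi,b\xi)=\phi_q(\xi)\,1_{K'}(b)/\mathrm{vol}(K'),
\]
where $K'\subset B_q^\times$ is a compact open subgroup fixing $\bh$. We extend this to a Schwartz function and average over $[\Z_q^\times]$. This proves the formula for $r=1$.

Now let $\ell\mid r$. Identify $\mathrm M_2(B_\ell)$ with $\End(Y)$, where $Y=\Q_\ell^4$ is a symplectic space, $*$ is the adjoint, and $Y_0=\Z_\ell^4$ is self-dual. The vector $x$ is a map $Y\to\Q_\ell^2$ with $xx^*\neq0$. We may identify it with the orthogonal projection onto a non-degenerate plane $Y_x\subset Y$. The cosets $bR_\ell^\times$ and $b'R_\ell^\times$ become lattices $\Lambda,\Lambda'\subset Y_x$.

Call the ideal generated by the symplectic form on a lattice its \emph{scale}. Since $n$ is a unit, the scale of $\Lambda$ is generated by $u\,\nr(b)$. The formula for $\dagger$ shows that $\Phi_\ell((b^{-1}\xi,b'^{-1}\xi)\,m(A,\nu))=1$ exactly when
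\[
\Lambda\supset xAY_0\text{ has scale }\nu,\qquad
\Lambda'\supset x(AY_0)^\vee\text{ has scale }\nu/\det A .
\]
The lattice $\Lambda_0=xY_0$ is dual to $Y_0\cap Y_x$, so it has scale $\ell^{-s}$ with $s\geq0$. Write $[\Lambda,\Lambda']$ for a pair of homothety classes, and $\Lambda\sim\Lambda_0$ for adjacency in the tree. The function $\Phi_\ell$ itself contributes $[\Lambda_0,\Lambda_0]$ if $s=0$, and nothing otherwise.

We evaluate the three terms of \eqref{hecke}. The last one is zero. The first has coefficient $\ell^3|\delta([\ell])|^2=\ell^{-1}$, and it counts pairs of lattices of scale $\ell^{-1}$ containing $\Lambda_0$. In the middle term, let $Y'=AY_0$ correspond to a plane $C\subset Y_0/\ell$. Then $Y''=\ell Y'^\vee$ corresponds to $C^\perp$. The condition is that $\Lambda\supset xY'$ and $\ell\Lambda'\supset xY''$ both have scale $\ell$.
\begin{itemize}
\item If $s=0$, then $Y_0/\ell$ is the orthogonal sum of two planes, and $C$ must meet each of them in a line. The first line determines $\Lambda=\ell\Lambda'\sim\Lambda_0$. There are $\ell+1$ choices for the second.
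\item If $s=1$, then $C$ must be the kernel of $Y_0/\ell\to\Lambda_0/\ell$. This plane is isotropic, because $Y_0\cap Y_x^\perp$ has scale $\ell$. It contributes $[\Lambda_0,\Lambda_0]$ once.
\item If $s\geq2$, then $\ell\Lambda_0$ lies in no lattice of scale $\ell$, and nothing contributes.
\end{itemize}
Altogether $T_\ell\Phi_\ell$ contributes
\[
\begin{cases}
\displaystyle\ell^{-1}\sum_{\Lambda,\Lambda'\sim\Lambda_0}[\Lambda,\Lambda']+\frac{\ell+1}{\ell^2}\sum_{\Lambda\sim\Lambda_0}[\Lambda,\Lambda]&\text{if }s=0,\\[10pt]
\displaystyle\frac{\ell+1}{\ell^2}\,[\Lambda_0,\Lambda_0]&\text{if }s=1 .
\end{cases}
\]
Since $\bg$ and $\bh$ are Hecke eigenvectors, the first sum acts on $\bg\otimes\bh$ as $\tr\sigma(\Frob_\ell)[\Lambda_0,\Lambda_0]$. It is cancelled in \eqref{bT}. So $\mathbf T_\ell\Phi_\ell$ contributes $\ell^{k/2-2}\sum[\Lambda,\Lambda]$, where $\Lambda\supset\Lambda_0$ runs over the lattices of scale $\ell^{-1}$. This is the local factor obtained from \eqref{Theta} on replacing $n$ by $n\ell$ and substituting $\ell u$ for $u$.
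\end{proof}

\subsection{Non-vanishing}
Put $\su_D=\prod_{\ell\mid D}\su_\ell$ and $U_D=\prod_{\ell\mid D}U_\ell$.

\begin{proposition}\label{nonzero}
One can choose $\bg$, $\bh$ and $\phi_q$ so that $\Theta$ is a $p$-adic modular form of weight $k$ and trivial character, with tame level supported on $Dq$, and so that the $f$-isotypic part of $\su_De\Theta$ is
\[
\sum_{i\geq0}c_if_\alpha(q^i\tau)\qquad\text{with }c_0\neq0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $\bg$ and $\bh$.} We claim that $\bG$ can be made to have a non-zero component in an infinite-dimensional automorphic representation. By strong approximation and the Zariski density of the norm one elements of $R[1/q]$, the values on $B_q^\times$ of a non-zero form of weight $j$ span $L_j$. So $(\bg,\bh)\mapsto\bG(1)$ is a non-zero pairing of finite rank between the local representations at $q$. If $k'>2$, this proves the claim. If $k'=2$ and $\bG$ were always a sum of characters, the pairing would be $\mathrm{SL}_2(\Q_q)$-invariant. That is impossible for a non-zero pairing of finite rank between infinite-dimensional irreducible representations.

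Let $f'$ be the newform attached to such a component. It has weight $k'$, trivial character and level $D$ times a power of $q$. For $\ell\mid D$, condition (Sign) gives
\begin{equation}\label{signs}
\varepsilon_\ell(f')=\varepsilon_\ell(g)\varepsilon_\ell(h)=-\varepsilon_\ell(f).
\end{equation}
Let $f^\flat=f'^{[q]}$, and let $Dq^j$ with $j\geq1$ be a level for it. Put $t'=(k-k'-2)/2$, which is non-negative by (Wt), and put $F=d^{t'}f^\flat$. Let $\mathcal E=\sum_{a\mid D}\mu(a)\,a\,E_2(a\tau)$, a holomorphic Eisenstein series of weight $2$ and level $D$.

\emph{Step 2: the choice of $\phi_q$.} We show that for each $0\leq i\leq j$ we can arrange that $\Theta$ equals
\[
\Theta_i=F^{[Dp]}\cdot\mathcal E(q^i\tau).
\]
Take $\phi_q=\phi_1(x_1)\phi_2(x_2)1_{\Z_q^\times}(u)$. In \eqref{Theta} we may then restrict to $u=1$ and $\nr(b)\in\widehat\Z^\times$, and the integrand is a product of two theta series.

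By strong approximation, every class of left $R$-ideals is represented by $\widehat Ry$ with $y\in B_q^\times$ of norm $q^i$. Let $\phi_2$ be the mass-weighted sum of the functions $1_{R_qy}$ over these classes. By Eichler's formula for the row sums of Brandt matrices, the second theta series is a fixed non-zero multiple of $\mathcal E(q^i\tau)$, independent of $b$.

Let $\phi_1$ be supported on elements of unit norm. Unfolding the integral of the first theta series gives
\[
\sum_{(n,Dpq)=1}n^{k/2-2}\,v\big((\mathsf T_n\bG_1)(1)\big)e^{2\pi in\tau},\qquad
\bG_1(b)=\int_{B_q^\times}\phi_1(y)\bG(by^{-1})\,dy,
\]
where the Brandt operator $\mathsf T_n$ acts on the $f'$-component by $n^{1-k'/2}a_n(f')$. Apply $v$ to the isotypic components of $\bG$ and restrict to the elements of $B_q^\times$ of unit norm. As in Step 1, the resulting functions are linearly independent. So we can choose $\phi_1$ to isolate $f'$. The series is then $F^{[Dp]}$ up to a non-zero constant, which we absorb in $\phi_1$.

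\emph{Step 3: removing the depletions.} For a $p$-adic form $H$ of weight $k$ and tame level $\Gamma_0(D^2q^j)$, let $\lambda_f(H)$ be the coefficient of $f_\alpha$ in the trace of $\su_DeH$ to level $Np$. Then $\lambda_f\circ\su_\ell=\alpha_\ell\lambda_f$ for $\ell\mid Dp$, where $\alpha_p=\alpha$ and $\alpha_\ell=a_\ell(f)$ for $\ell\mid D$.

Suppose that $\lambda_f(\Theta_i)=0$ for all $i\leq j$. We remove the depletion at one prime $\ell\mid Dp$ at a time, suppressing the other primes from the notation. Let $\mathcal Y$ be the span of $F$ if $\ell\mid D$, and of $F$ and $\sv_pF$ if $\ell=p$. This space is stable under $\su_\ell$. For $F_1\in\mathcal Y$, the form $F_1-\sv_\ell\su_\ell F_1$ is a multiple of $F^{[\ell]}$. If $H$ has weight $2$ and $\su_\ell H=\beta H$, then the identity $\su_\ell(\sv_\ell F_1\cdot H)=F_1\cdot\su_\ell H$ gives
\begin{equation}\label{euler}
\lambda_f\big((F_1-\sv_\ell\su_\ell F_1)H\big)=\lambda_f\big((1-\beta\alpha_\ell^{-1}\su_\ell)F_1\cdot H\big).
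\end{equation}

For $\ell\mid D$ take $H=\mathcal E(q^i\tau)$ and $\beta=1$. The operator $1-\alpha_\ell^{-1}\su_\ell$ acts on $\mathcal Y$ by $1\pm\ell^{-1}\neq0$.

For $\ell=p$ take for $H$ the two $p$-stabilizations of $\mathcal E(q^i\tau)$, with $\beta=1$ and $\beta=p$. The left side of \eqref{euler} is still zero, because $\su_p$ kills the product of $F^{[p]}$ with anything in the image of $\sv_p$. The operator $1-\beta\alpha^{-1}\su_p$ is invertible on $\mathcal Y$. For $\beta=1$ this holds because the eigenvalues of $\alpha^{-1}\su_p$ have complex absolute value $p^{-1}$. For $\beta=p$ it holds because they are $p$-adically integral.

We conclude that $\lambda_f(F\cdot\mathcal E(q^i\tau))=0$ for all $i\leq j$.

\emph{Step 4: the Rankin--Selberg integral.} Let $\mathsf d$ be the Maass--Shimura operator, and let $E_2^*$ be the nearly holomorphic Eisenstein series of weight $2$. For $H$ in the span of the $E_2^*(a\tau)$ with $a\mid Dq^j$, put $I(H)=\langle \mathsf d^{t'}f^\flat\cdot H,f\rangle$. The ordinary projection factors through holomorphic projection \cite{Hi1}. So Step 3 gives $I(\mathcal E(q^i\tau))=0$ for $i\leq j$.

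By \eqref{signs}, the Atkin--Lehner involutions satisfy $I(w_\ell H)=-I(H)$ for $\ell\mid D$. Since $\mathcal E=\prod_{\ell\mid D}(1-w_\ell)E_2^*$, it follows that $I$ vanishes on the whole span. This span contains the Eisenstein series of the cusp $\infty$ of $\Gamma_0(Dq^j)$. For that series, \cite[Theorem 2]{Shm} shows that $I$ is a non-zero multiple of
\[
\sum_na_n(f)a_n(f^\flat)n^{-s}\Big|_{s=(k+k')/2}.
\]
Up to non-zero factors, this is the value at $1$ of the unitarily normalized function $L(s,f\times f')$. It is finite because $k\neq k'$, and it is non-zero by \cite{Sha}. This is a contradiction.

Hence, for some $i$, the $f$-isotypic part of $\su_De\Theta_i$ is a non-zero sum $\sum_ac_af_\alpha(q^a\tau)$. Choose $a$ with $c_a\neq0$, and replace $\phi_q(x,u)$ by $\phi_q(x,q^au)$. This replaces $\Theta_i$ by a non-zero multiple of $\su_q^a\Theta_i$. The $f$-isotypic part still has the stated shape, and its first coefficient is now non-zero.
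\end{proof}

\subsection{The congruence with cusp forms}

\begin{theorem}\label{cong}
Suppose that $\Lp(f,g,h)=0$. Then, for a suitable level $K$, there is a continuous homomorphism $y:\TT\to\O$ which specializes the determinant of Lemma \ref{T} to $\psi$, and which satisfies
\[
y(U_p)=\alpha,\qquad y(\langle u\rangle)=u^{k/2+2},\qquad y(U_\ell)=\varepsilon_\ell(f)\quad(\ell\mid D).
\]
\end{theorem}

\begin{proof}
Make the choices of Propositions \ref{nonzero} and \ref{scalar}. Let $f_1,\dots,f_r$ be the eigensystems other than $f$ that occur in $e\Theta$ or in Proposition \ref{singular}. Choose distinct odd good primes $\ell_i$ with $a_{\ell_i}(f_i)\neq a_{\ell_i}(f)$, and put
\[
\mathcal F=\prod_i\big(\mathbf T_{\ell_i}-a_{\ell_i}(f_i)\big)\,U_D\,e\Psi .
\]
By Lemma \ref{inV} and Proposition \ref{singular}, $\mathcal F$ lies in $\cV$ and all its singular coefficients vanish. By Proposition \ref{cusp}, $\mathcal F\in e\cV^0$.

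On the coefficients at $(n\cdot1,1)$, the operator $U_p$ acts as $\su_p$. For $\ell\mid D$ the operator $U_\ell$ acts as $\ell^{1-k/2}\su_\ell$; the factor is $\ell^3\langle\ell\rangle^{-1}$, by invariance under the rational element $[\ell]$. So Propositions \ref{scalar} and \ref{nonzero} show that $\mathcal F(1,1)\neq0$. Define a continuous linear form on $\TT$ by
\[
y(x)=(x\mathcal F)(1,1)/\mathcal F(1,1).
\]
Let $x$ be a monomial in the $U_\ell$ and the $\langle u\rangle$. The same propositions show that $y(x)$ is the corresponding monomial in the values stated in the theorem. They also show that
\[
y\Big(x\prod_{\ell\in\Sigma}T_\ell\Big)=y(x)\prod_{\ell\in\Sigma}\tr\psi(\Frob_\ell)
\]
for every finite set $\Sigma$ of odd good primes different from the $\ell_i$.

Let $\mathrm{Tr}:G_S\to\TT$ be the trace of the determinant. By Chebotarev's theorem and continuity, $y(x\prod_j\mathrm{Tr}(\gamma_j))=y(x)\prod_j\tr\psi(\gamma_j)$ for all $\gamma_j\in G_S$. So $y$ is multiplicative on the subalgebra generated by the monomials $x$ and the traces. This subalgebra contains $8!$ times every coefficient of every characteristic polynomial. As $y$ is linear and continuous, it is multiplicative on $\TT$. Its values lie in $E$ and are bounded, so they lie in $\O$.
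\end{proof}

\section{The converse theorem for diagonal cycles}

\subsection{Selmer groups of triple products}
We have $V\cong V^\vee(1)$. For $\ell\neq p$, no Frobenius eigenvalue on $V$ equals $1$. This follows from Deligne's bound if $\ell\nmid N$, and from (Sign) if $\ell\mid N$. By local duality and the Euler characteristic formula, $H^1(\Q_\ell,V)=0$. So only the conditions at $p$ matter.

\begin{lemma}\label{selmer}
Under the hypotheses of Theorem \ref{A}, we have $\Sel^+(V)=0$.
\end{lemma}

\begin{proof}
The Hodge--Tate weights of $V^-$ are
\[
1-\tfrac k2\pm\tfrac{k_g+k_h-2}{2},\qquad 1-\tfrac k2\pm\tfrac{k_g-k_h}{2}.
\]
For balanced weights exactly one of them is positive. Also $H^0(\Q_p,V^-)=0$ by Deligne's bound. So $H^1_{\rm f}(\Q_p,V^-)$ is a line. By (Loc) it is spanned by the image $s^-$ of a generator $s$ of $H^1_{\rm f}(\Q,V)$.

Let $s'\in\Sel^+(V)$. Its restriction to $G_{\Q_p}$ comes from a class $c\in H^1(\Q_p,V^+)$. The representations $V^+$ and $V^-$ are Kummer dual, and global reciprocity gives $\langle c,s^-\rangle=0$. Hence $c\in H^1_{\rm f}(\Q_p,V^+)$. It follows that $s'\in H^1_{\rm f}(\Q,V)$, so $s'$ is a multiple of $s$. Its image in $H^1(\Q_p,V^-)$ is zero, so $s'=0$.
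\end{proof}

\subsection{Construction of a Selmer class}

\begin{proposition}\label{ribet}
If there is a homomorphism $y$ as in Theorem \ref{cong}, then $\Sel^+(V)\neq0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a family through $y$.} Take an irreducible component of $\TT$ through $y$. Let $\mathbb I$ be its normalization in a finite extension of its fraction field, over which the determinant comes from a sum $\rho$ of absolutely irreducible representations. Then $\mathbb I$ is finite over the component. We extend $y$ to $\mathbb I$, enlarging $E$ if necessary.

The trace form on the algebra generated by $\rho(G_S)$ is non-degenerate. So the matrix entries of $\rho$ are continuous functions with values in a finitely generated $\mathbb I$-module. In particular $\rho$ can be specialized on a dense open subset of $\mathrm{Spec}\,\mathbb I$. By Lemma \ref{T}, there is a Zariski dense set $\mathcal Z$ of points, lying over classical points $z$, at which the constituents of $\rho$ stay irreducible and $\rho$ specializes to $\rho_z$. It follows that $\rho$ is self-dual.

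Choose a complete discrete valuation ring $\mathcal A$ dominating the localization of $\mathbb I$ at $\ker y$. Its residue field $\mathbf k$ contains $E$, and the semisimplified reduction of $\rho$ is $\psi\otimes\mathbf k$. The three summands of $\psi$ have different weights, and $\rho_f$ is absolutely irreducible. So exactly one constituent $\rho_0$ of $\rho$ has $\rho_f^\vee$ in its reduction. We establish three properties of $\rho_0$.

(i) \emph{It has a $G_{\Q_p}$-stable line whose character reduces to $(\rho_f^-)^{-1}$.} Consider the character $\mu=\chi^{-3}\langle\chi\rangle\unr(U_p)^{-1}$ with values in $\mathbb I^\times$. The existence of a $\mu$-eigenline is a closed condition. It holds on $\mathcal Z$ by Proposition \ref{galois}(2), so it holds for $\rho$. The specialization of $\mu$ at $y$ is $\chi^{k/2-1}\unr(\alpha)^{-1}=(\rho_f^-)^{-1}$. This character occurs in $\rho_f^\vee$, and it occurs only once in $\psi|_{G_{\Q_p}}$. Indeed, it differs from the other character of $\rho_f^\vee$ by its Hodge--Tate weight. It differs from the constituents of $\rho_f$ and $\sigma$ by the complex absolute value of crystalline Frobenius. So the line lies in $\rho_0$.

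(ii) \emph{Its dimension exceeds $2$.} At a point of $\mathcal Z$, the character $\det\rho_0$ is crystalline at $p$ and its Frobenius values have absolute value $1$. So it has finite order and is unramified at $p$. By density $\det\rho_0$ is unramified at $p$. But $\det\rho_f^\vee=\chi^{-1}$ is ramified there.

(iii) \emph{If it is self-dual, then it is orthogonal.} The symmetry of its invariant form can be tested at a general point of $\mathcal Z$. There $\rho_z$ is orthogonal and, having distinct Hodge--Tate weights, multiplicity free. So its form is non-degenerate on each self-dual constituent.

\emph{Step 2: the extension.} Lift to the order $\mathcal A[\rho_0(G_S)]$ a primitive idempotent belonging to $\rho_f^\vee$. A non-zero vector in its image generates a stable lattice $\Lambda$ whose reduction $\overline\Lambda$ has $\rho_f^\vee$ as its unique irreducible quotient. By (ii), $\overline\Lambda$ has a quotient $\mathcal M$ which is a non-split extension
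\[
0\to\tau\to\mathcal M\to\rho_f^\vee\to0,
\]
where $\tau$ is either $\rho_f$ or an irreducible summand of $\sigma$. By Step 1, its cocycle is continuous and takes values in a finite-dimensional $E$-vector space. So it gives a non-zero class
\[
c\in H^1(G_S,\rho_f\otimes\tau)\otimes_E\mathbf k .
\]
The line in (i) reduces to a line in $\overline\Lambda$. By multiplicity one, it maps onto the line $(\rho_f^-)^\vee\subset\rho_f^\vee$. So the extension splits over that line as a representation of $G_{\Q_p}$. In other words,
\begin{equation}\label{locp}
c\text{ maps to zero in }H^1(\Q_p,\rho_f^-\otimes\tau)\otimes\mathbf k .
\end{equation}
If $\tau$ is a summand of $\sigma$, then $c$ is a non-zero element of $\Sel^+(V)\otimes\mathbf k$, and we are done. We assume from now on that $\tau=\rho_f$, and derive a contradiction.

\emph{Step 3: $c$ is a Kummer class.} The reduction of $\rho_0^\vee$ now contains $\rho_f^\vee$. So $\rho_0$ is self-dual, and orthogonal by (iii). Scale its form so that it is integral on $\Lambda$ and non-zero on $\overline\Lambda$. The kernel of $\overline\Lambda\to\mathcal M$ has only constituents of $\sigma$, while the socle of $\overline\Lambda^\vee$ is $\rho_f$. So this kernel lies in the radical, and the form descends to $\mathcal M$.

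The image of the resulting non-zero map $\mathcal M\to\mathcal M^\vee$ contains both $\rho_f$ and $\rho_f^\vee$ as constituents. Thus the form on $\mathcal M$ is non-degenerate. The plane $\rho_f$ is isotropic, since $\rho_f\not\cong\rho_f^\vee$. It follows that $c$ takes values in $\bigwedge^2\rho_f=E(1)$. By Kummer theory,
\[
c\in\Z[1/Dpq]^\times\otimes\mathbf k .
\]
The map $\bigwedge^2\rho_f\to\rho_f^-\otimes\rho_f$ is injective, and its cokernel $(\rho_f^-)^2$ has no invariants. So \eqref{locp} shows that $c$ restricts to zero on $G_{\Q_p}$.

\emph{Step 4: $c$ has valuation zero at each $\ell\mid D$.} Put $\varepsilon=\varepsilon_\ell(f)$. The Frobenius eigenvalues at $\ell$ on $\rho_f\oplus\rho_f^\vee$ are $\varepsilon\ell,\varepsilon,\varepsilon,\varepsilon\ell^{-1}$. By (Sign), those on $\sigma$ are their negatives. Let $\mathcal N$ be the monodromy operator of $\rho$ at $\ell$. It is compatible with specialization, and it multiplies Frobenius eigenvalues by $\ell$.

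Suppose that $c$ has non-zero valuation at $\ell$. The module $\mathcal M$ is the tensor product of $\rho_f^\vee$ with the Kummer extension of $c$, and both factors have non-zero monodromy. So $\mathcal N^2\neq0$ on $\mathcal M$. Let $\beta$ be the unique Frobenius eigenvalue of $\rho$ that reduces to $\varepsilon\ell^{-1}$. Then $\mathcal N^2$ is non-zero on its eigenline, so $\ell\beta$ and $\ell^2\beta$ are eigenvalues as well.

Self-duality forces $\ell^2\beta=\beta^{-1}$, and hence $\ell\beta=\varepsilon$. The other eigenvalue reducing to $\varepsilon$ is then its own inverse, so it too equals $\varepsilon$. Thus the generalized $\varepsilon$-eigenspace of $\rho$ has dimension exactly two, and $\mathcal N$ is non-zero on it. The same holds at a general point of $\mathcal Z$.

By Proposition \ref{galois}(3) and density, $U_\ell\in\mathbb I$ is a Frobenius eigenvalue of $\rho$. It reduces to $\varepsilon$, so it equals $\varepsilon$. The second part of Proposition \ref{galois}(3) now says that $\mathcal N$ vanishes on this eigenspace at a general point of $\mathcal Z$. This contradiction proves the claim.

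\emph{Step 5: the prime $q$.} The class $c$ has valuation zero at every prime dividing $Dp$. So it is a multiple of the Kummer class of $q$. It restricts to zero at $p$, whereas $\log_pq\neq0$. Hence $c=0$, which is the required contradiction.
\end{proof}

\subsection{The proofs of the main results}

\begin{proof}[Proof of Theorem \ref{C}]
Combine Theorem \ref{cong} and Proposition \ref{ribet}.
\end{proof}

For Theorem \ref{A} we need the explicit reciprocity law for diagonal classes.

\begin{theorem}[Darmon--Rotger \cite{DR}; Bertolini--Seveso--Venerucci {\cite[Theorem A]{BSV}}]\label{erl}
Suppose that the weights are balanced, that $p\nmid N$, and that $f$ is ordinary at $p$. Let $\eta_f$ be the unit root de Rham class of $f$, and let $\omega_g,\omega_h$ be the holomorphic classes of $g,h$. Then the Bloch--Kato logarithm of the restriction of $\kappa(f,g,h)$ to $G_{\Q_p}$, evaluated on $\eta_f\otimes\omega_g\otimes\omega_h$, is a non-zero multiple of $\Lp(f,g,h)$.
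\end{theorem}

The multiple consists of a factorial and of Euler factors at $p$, which are non-zero by Deligne's bound.

\begin{proof}[Proof of Theorem \ref{A}]
Lemma \ref{selmer} gives $\Sel^+(V)=0$. Theorem \ref{C} then gives $\Lp(f,g,h)\neq0$, and Theorem \ref{erl} gives $\kappa(f,g,h)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Take $g=h=f$. Then (Sign) and (Wt) hold, and $V=\Sym^3\rho_f(-1)\oplus\rho_f^{\oplus2}$. Since $L(f,k/2)\neq0$, Kato's theorem \cite[Theorem 14.2]{Ka} gives $H^1_{\rm f}(\Q,\rho_f)=0$. So $H^1_{\rm f}(\Q,V)$ is the given line.

The kernel of $\Sym^3\rho_f(-1)\to V^-$ is $(\rho_f^+)^3(-1)$. The cokernel has no $G_{\Q_p}$-invariants, by Deligne's bound. So the hypothesis at $p$ implies (Loc), and Theorem \ref{A} applies.
\end{proof}

\end{document}
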